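\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\wt}{\widetilde}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Li}{Li}

\begin{document}

\title{Critical Level Statistics of Power-Law Random Band Matrices}
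\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the level statistics along the whole critical line of the power-law random band matrix, in a scaling limit at the spectral edge. Let $H$ be the $N\times N$ complex Gaussian band matrix whose variance profile is the periodic Cauchy density of width $W$, with $(\log N)^{C}\le W\le N^{2/3}/\log N$. We prove that near the energy $2-\mu/(2\pi W)$, on the scale of the level spacing and in $L^1$ with respect to $\mu$, the eigenvalues converge to the determinantal process of free fermions at unit temperature and chemical potential $\mu$. This process has level repulsion and a linear number variance, and its compressibility takes every value in $(0,1)$ as $\mu$ varies. In this limit the result establishes, at all couplings, the equivalence with the Moshe--Neuberger--Shapiro ensemble that Kravtsov and Muttalib proposed on the basis of weak-coupling calculations. The proof couples the two ensembles one length scale at a time, and keeps their spectra aligned by a feedback of negligible relative entropy.
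\end{abstract}

\maketitle

\section{Introduction}

The phases of a disordered quantum system in the sense of Anderson \cite{And} can be recognized from the spacings of its eigenvalues. Localized states produce a Poisson process, and extended states produce the Wigner--Dyson statistics. At the transition physicists predict a third kind, the \emph{critical level statistics} \cite{SSSLS,EM}. Nearby levels repel as in a metal, the number variance grows linearly as in an insulator, and neither feature changes when the system is enlarged.

For one-dimensional random band matrices of size $N$ and bandwidth $W$, the two phases are now well understood. Bulk states are delocalized for $W\gg N^{1/2}$ \cite{YY,ER} and localized for $W\ll N^{1/2}$ \cite{Dro}. Ghosal and Remy \cite{GR} have constructed the limit in the crossover $N\asymp W^2$. This crossover takes place at a single length scale, since a longer system is localized.

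A model that stays critical over arbitrarily many scales was introduced by Mirlin, Fyodorov, Dittes, Quezada and Seligman \cite{MFDQS}. Their \emph{power-law random band matrix} (PRBM) has independent entries, with variances decaying like $(|i-j|/W)^{-1-\alpha}$. The transition is predicted at $\alpha=1$. There the model should have a whole line of critical points, running from the Wigner--Dyson to the Poisson statistics \cite[Section III]{EM}. Fan, Yang and Yin \cite{FYY} recently proved the predicted lower bounds on the localization length for every $\alpha$. For $\alpha=1$ and $W\ge N^\varepsilon$ they also showed that the bulk statistics are those of the GUE, which is one endpoint of the critical line.

There is a candidate for the rest of the line. Moshe, Neuberger and Shapiro \cite{MNS} found a unitarily invariant ensemble whose eigenvalues are free fermions at positive temperature. Its scaling limits are studied in \cite{Joh,DLMS,LW}. The MNS ensemble can be viewed as a PRBM with $\alpha=1$ whose sites have been moved to random positions, drawn from a particular interacting gas. Its solution depends on integrating over these positions. Kravtsov and Muttalib \cite{KM} observed that the two-level correlations of the two models agree at weak coupling, and proposed that the models belong to one universality class. Whether they agree beyond weak coupling has been examined numerically and by virial expansions \cite{NK,KYC}. For fixed small bandwidth, \cite{KYC} reports a discrepancy at second order.

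\subsection{Overview of the main results}

We study the standard periodic PRBM with $\alpha=1$, normalized so that its limiting spectrum is $[-2,2]$. Heuristically, the position on the critical line at energy $E$ is set by the conductance, which is of order $W(4-E^2)$. For large $W$ the critical line should therefore lie within distance $O(1/W)$ of the edges. This window contains on the order of
\[
\cN:=NW^{-3/2}
\]
eigenvalues. Theorem \ref{thm:main} shows that around $E=2-\mu/(2\pi W)$ these eigenvalues form the determinantal process with kernel
\begin{equation}\label{eq:kernel}
K_\mu(y,y')=\frac1{2\pi}\int_\R\frac{e^{\ii p(y-y')}}{1+e^{p^2-\mu}}\,\dd p .
\end{equation}
The limit is the same for all system sizes, from just above $W^{3/2}$ up to $\exp(W^c)$. To our knowledge, this is the first rigorous computation of scale-invariant critical statistics for a band matrix with independent entries.

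The edge of band matrices was analyzed by Sodin \cite{Sod} and, for stable variance profiles, by Liu and Zou \cite{LZ}. Their moment method describes the spectrum on the scale of the whole edge window. It sees individual eigenvalues when the window contains boundedly many of them, which for $\alpha=1$ means $W\gtrsim N^{2/3}$. We work in the complementary range, where the level spacing is smaller than the window by the factor $\cN$.

Our result has three restrictions. It is for complex Gaussian entries with the Cauchy profile. It holds for most energies, and not at a prescribed one. It requires $W\to\infty$, so it does not decide the question for fixed $W$.

\subsection{New ideas}

We deduce Theorem \ref{thm:main} from a comparison with the MNS ensemble. In that ensemble, energy-averaged local statistics near the edge deviate from their mean with probability $e^{-c\cN}$. They are therefore shared by every law with relative entropy $o(\cN)$. Entropy is used in a similar way in \cite{ESY}.

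The two direct comparisons fail. Moving the sites to their MNS positions changes the variances by a relative amount of about $1/W$. This costs an entropy of order at least $N/W$, which is much larger than $\cN$. If we instead build both matrices from the same Gaussian variables, their edge eigenvalues agree to within $W^{-1-c}$. But the level spacing is $\sqrt W/N$, which may be superpolynomially smaller.

We combine the two approaches. We write $H$ as a sum of independent layers with increasing ranges $r$, and add the layers to both matrices in turn. After each layer we add a small correction to the MNS matrix, which realigns the two edges. The correction is then regarded as a shift of the mean of the \emph{next} Gaussian layer. Corrections of this kind come from the asymptotic coupling method for stochastic evolution equations \cite{HMS}.

The main issue is the cost. Let $\nu^2$ be the ratio of the correlation length of the edge window to $r$. In units of the window, a layer of range $r$ is a perturbation of norm about $\nu$. The next layer can absorb only a shift that is small compared with $\nu^2$. We gain the missing power of $\nu$ by maintaining a unitary $V$ that intertwines the two edges, and by conjugating the noise with $V$. The first-order discrepancy then connects the edge only to the rest of the spectrum, and is removed at no cost by updating $V$. What remains is of size $W^{-c}\nu^2$ at every scale.

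\medskip
\noindent\textbf{Organization of the remaining text.}
Section \ref{sec:model} states the results and derives the critical statistics from the comparison theorem. Section \ref{sec:comp} constructs the coupling and reduces the comparison theorem to three lemmas. These are proved in Sections \ref{sec:layer}, \ref{sec:initial} and \ref{sec:apriori}. Appendix \ref{sec:mns} contains the facts that we need about the MNS ensemble.

\medskip
\noindent\textbf{Notation.}
We put $L:=\log N$ and always take $N$ large. The letters $c,C$ denote positive constants that may vary between occurrences. An event holds \emph{with high probability} (w.h.p.) if its complement has probability $O(N^{-D})$ for every fixed $D$. We view $\Z_N$ as a subset of the circle $\T:=\R/N\Z$, and $|x|$ is the distance from $x\in\T$ to $0$. For an arc $I$, the corresponding coordinate projection is $\one_I$. Functions on $\Z_N$ are identified with diagonal matrices. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$, and $\Ent(\cdot|\cdot)$ is relative entropy. Eigenvalues are listed in decreasing order. A prime never denotes a derivative.

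\section{The model and main results}\label{sec:model}

\subsection{The critical power-law random band matrix model}

A \emph{Gaussian matrix with profile $\Sigma$} is a Hermitian matrix with centered, jointly Gaussian entries such that $\E H_{ij}H_{kl}=\Sigma_{ij}\delta_{il}\delta_{jk}$.

\begin{definition}[Critical PRBM]\label{def:model}
Let $q:=e^{-2\pi W/N}$ and $Z:=\coth(\pi W)$. For $x\in\T$ put
\begin{equation}\label{eq:s}
s(x):=\frac1Z\sum_{n\in\Z}\frac{W/\pi}{W^2+(x+nN)^2}=\frac{1-q^2}{ZN\,|1-qe^{2\pi\ii x/N}|^2}.
\end{equation}
Let $H$ be the Gaussian matrix with the doubly stochastic profile $S_{ij}:=s(i-j)$, $i,j\in\Z_N$.
\end{definition}

Thus $s(x)$ is proportional to $[1+\sin^2(\pi x/N)/\sinh^2(\pi W/N)]^{-1}$, which is the usual periodic form of the model \cite{EM}. It is also the profile induced by the $1$-stable density in \cite{FYY}. We assume throughout that
\begin{equation}\label{eq:range}
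(\log N)^{C_0}\le W\le N^{2/3}/\log N,
\end{equation}
where $C_0$ is a sufficiently large absolute constant. In particular $\cN\ge L^{3/2}$.

For a finite configuration $\lambda=(\lambda_i)$ in $\R$ and $\mu\in\R$, define
\[
E_\mu:=2-\frac{\mu}{2\pi W},\qquad \xi_\mu(\lambda):=\sum_i\delta_{y_i},\qquad y_i:=\frac{N}{\sqrt{2\pi W}}(\lambda_i-E_\mu).
\]
Let $\cP_\mu$ be the law of the determinantal process with kernel \eqref{eq:kernel}.

\begin{definition}[MNS ensemble]
Let the Hermitian matrix $M$ and the unitary matrix $U$ have a joint law proportional to
\[
\exp\Big(-\frac{ZN}{2(1-q^2)}\Tr(M-qUMU^*)^2\Big)\,\dd M\,\dd U,
\]
where $\dd U$ is Haar measure. Let $\mathbb M$ be the law of the spectrum of $M$. We write the eigenvalues of $U$ as $e^{2\pi\ii x_j/N}$ with $0\le x_1<\dots<x_N<N$, and regard $u_j:=x_j-j$ as a function on $\Z_N$. We call $x=(x_j)$ \emph{regular} if
\begin{equation}\label{eq:regular}
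|u_i-u_j|\le L^3(1+|i-j|/W)^{1/2}\qquad\text{for all }i,j\in\Z_N .
\end{equation}
\end{definition}

The next lemma is proved in Appendix \ref{sec:mns}. Its algebraic part goes back to \cite{MNS}; see also \cite{Joh,LW}.

\begin{lemma}\label{lem:mns}
Assume \eqref{eq:range}.
\begin{itemize}
\item[(i)] Given $U$, the matrix $M$ written in an eigenbasis of $U$ is Gaussian with profile $s(x_i-x_j)$.
\item[(ii)] The configuration $x$ is regular w.h.p.
\item[(iii)] $\mathbb M$ is the law of a determinantal process $\mathcal X$ with Hermitian kernel, conditioned on an event of probability at least $1/N$.
\item[(iv)] For each $\mu$, the law of $\xi_\mu(\mathcal X)$ converges to $\cP_\mu$. For a compact interval $J$, the expected number of points of $\mathcal X$ in $\{E_\mu:\mu\in J\}$ is $O(\cN)$.
\end{itemize}
\end{lemma}

\subsection{Main results}

A \emph{local observable} is a function of the form $O(\xi)=\Phi(\xi(f_1),\dots,\xi(f_n))$, where $\Phi$ is bounded and Lipschitz, and the $f_i$ are Lipschitz with compact support. Local observables determine convergence in law of point processes.

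\begin{theorem}[Critical statistics]\label{thm:main}
Assume \eqref{eq:range}, and let $\lambda$ be the spectrum of the matrix $H$ in Definition \ref{def:model}. Fix a compact interval $J\subset\R$ and a local observable $O$. For any deterministic measurable functions $g_N:J\to[-1,1]$,
\begin{equation}\label{eq:main}
\int_J g_N(\mu)\big[O(\xi_\mu(\lambda))-\cP_\mu(O)\big]\,\dd\mu\longrightarrow0\qquad\text{in probability.}
\end{equation}
In particular,
\begin{equation}\label{eq:mainL1}
\int_J\big|\E\, O(\xi_\mu(\lambda))-\cP_\mu(O)\big|\,\dd\mu\longrightarrow0 .
\end{equation}
\end{theorem}

\begin{corollary}[Gap probability]\label{cor:gap}
For each $b>0$, in probability,
\[
\mathrm{Leb}\{\mu\in J:\xi_\mu(\lambda)([0,b])=0\}\longrightarrow\int_J\det(1-K_\mu)_{L^2[0,b]}\,\dd\mu .
\]
\end{corollary}

\begin{remark}
The process $\cP_\mu$ has density $\rho(\mu)=-\Li_{1/2}(-e^\mu)/(2\sqrt\pi)$, and its two-point function vanishes quadratically on the diagonal. By Plancherel's theorem, the ratio of the variance to the mean of the number of points in a long interval tends to
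\[
\chi(\mu)=\partial_\mu\log\rho(\mu)=\frac{\Li_{-1/2}(-e^\mu)}{\Li_{1/2}(-e^\mu)}\in(0,1).
\]
This is the level compressibility. After rescaling to unit density, $\cP_\mu$ tends to the sine process as $\mu\to+\infty$, with $\chi\to0$. It tends to the Poisson process as $\mu\to-\infty$, with $\chi\to1$.
\end{remark}

Theorem \ref{thm:main} rests on the following comparison, which matches individual eigenvalues to within a vanishing fraction of their spacing.

\begin{theorem}[Comparison with the MNS ensemble]\label{thm:comp}
There is a constant $c>0$ with the following property. Under \eqref{eq:range}, the matrix $H$ can be coupled with a random Hermitian matrix $H'$ whose spectrum $\lambda'$ satisfies
\begin{equation}\label{eq:ent}
\Ent\big(\mathrm{Law}(\lambda')\,\big|\,\mathbb M\big)\le W^{-c}\cN,
\end{equation}
in such a way that w.h.p.
\begin{equation}\label{eq:close}
|\lambda_i-\lambda_i'|\le W^{-c}\,\frac{\sqrt W}{N}\qquad\text{for all $i$ with }\max(\lambda_i,\lambda_i')\ge2-W^{-1+c}.
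\end{equation}
\end{theorem}

\subsection{Critical statistics from the comparison theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:gap}]
Put $\Psi(\lambda):=\cN\int_Jg_N(\mu)O(\xi_\mu(\lambda))\,\dd\mu$. Let $J^+$ be the $1$-neighborhood of $J$, and let $n(\lambda)$ be the number of points of $\lambda$ in $\{E_\mu:\mu\in J^+\}$. Only these points affect $\Psi$. Each of them affects the integrand on a set of $\mu$ of measure $O(1/\cN)$. Hence adding or removing a point changes $\Psi$ by $O(1)$.

Pemantle and Peres \cite[Theorem 3.5]{PP} proved the following. If a determinantal process with Hermitian kernel has expected size $\bar n$, and adding a point changes $f$ by at most $1$, then
\[
\mathbb P(|f-\E f|\ge a)\le5\exp\Big(-\frac{a^2}{16(a+2\bar n)}\Big).
\]
We apply this to $\Psi$ and to $n$, for the restriction of $\mathcal X$ to the above interval. By Lemma \ref{lem:mns}(iv), $\E\, n(\mathcal X)=O(\cN)$ and $\E\Psi(\mathcal X)=\cN\int_Jg_N\cP_\mu(O)\,\dd\mu+o(\cN)$. Fix $\eta>0$, and let $\mathcal A$ be the set of configurations with
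\[
\Big|\Psi-\cN\int_Jg_N\cP_\mu(O)\,\dd\mu\Big|>\eta\cN\qquad\text{or}\qquad n>C\cN .
\]
For large $C$, Lemma \ref{lem:mns}(iii) and $\cN\ge L^{3/2}$ give $\mathbb M(\mathcal A)\le10Ne^{-2c_\eta\cN}\le e^{-c_\eta\cN}$ for some $c_\eta>0$. By the entropy inequality and \eqref{eq:ent},
\[
\mathbb P(\lambda'\in\mathcal A)\le\frac{W^{-c}\cN+\log2}{c_\eta\cN}\longrightarrow0 .
\]
When \eqref{eq:close} holds, replacing $\lambda_i'$ by $\lambda_i$ for one index at a time gives $|\Psi(\lambda)-\Psi(\lambda')|\le CW^{-c}n(\lambda')$. This proves \eqref{eq:main}.

For \eqref{eq:mainL1}, let $g_N$ be the sign of $\E\, O(\xi_\mu(\lambda))-\cP_\mu(O)$ and take expectations in \eqref{eq:main}. For the corollary, bound the indicator of $\{\xi([0,b])=0\}$ from below and above by local observables $(1-\xi(f))_+$, where $f\ge0$ approaches $\one_{[0,b]}$ from above and below.
\end{proof}

\section{Proof of the comparison theorem}\label{sec:comp}

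\subsection{Notation and tools}

We choose first a large constant $B$, then a small constant $\varepsilon>0$, and finally the constant $C_0$ in \eqref{eq:range}. Set
\begin{equation}\label{eq:param}
\delta:=W^{-1/40},\quad\Lambda:=W^\varepsilon,\quad\kappa:=\frac\Lambda W,\quad\ell:=\frac W{\sqrt\kappa},\quad r_k:=\Lambda^{B+k}\ell,\quad\nu_k:=\Big(\frac{\ell}{r_k}\Big)^{1/2}.
\end{equation}
In an expression $\Lambda^C$, the exponent is always independent of $B$ and $\varepsilon$. For each of the finitely many exponents that occur, we may therefore assume
\begin{equation}\label{eq:hier}
\Lambda^C\nu_k\le2^{-k-3},\qquad\Lambda^{B+C}\le W^{1/200},\qquad\Lambda\ge L^{100}.
\end{equation}

\medskip
\noindent\textbf{The flow.}
Let $p_r$ be the centered Gaussian density with variance $r^2$, periodized on $\T$, and let $\varsigma_r:=\sum_{j\in\Z_N}p_r(j)\ge1$. Let $\varpi$ be the law of $W/|g|$ for a standard normal variable $g$. Since a Cauchy variable is a ratio of two normal variables, $s=Z^{-1}\int p_r\,\varpi(\dd r)$. We use the time parameter
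\[
t(r):=Z^{-1}\int_0^r\varsigma_{r'}\,\varpi(\dd r')\in[0,1),
\]
and denote its inverse by $r(t)$. For $r\ge W/2$ we have $\dd t\asymp Wr^{-2}\dd r$ and $1-t\asymp W/r$. With $r=r(t)$, put
\[
s_t:=p_r/\varsigma_r,\qquad\phi_{t,a}(x):=\varsigma_r^{-1/4}\,p_{r/\sqrt2}(x-a)^{1/2}\quad(a\in\T).
\]
Then $s=\int_0^1s_t\,\dd t$, the matrix $s_t(i-j)$ is stochastic, and
\begin{equation}\label{eq:conv}
\int_\T\phi_{t,a}(x)^2\phi_{t,a}(y)^2\,\dd a=s_t(x-y).
\end{equation}
Let $\beta$ be a white noise on $[0,1]\times\T$ with values in the Hermitian matrices, normalized by $\E\beta_{ij}\beta_{kl}=\delta_{il}\delta_{jk}\,\dd t\,\dd a$. Write $\phi_a$ for the diagonal matrix with entries $\phi_{t,a}(j)$, and define
\begin{equation}\label{eq:flow}
H_0=0,\qquad\dd H_t=\int_\T\phi_a\,\beta(\dd t,\dd a)\,\phi_a .
\end{equation}
By \eqref{eq:conv}, we may take $H=H_1$. As in \cite{vSW,YY,FYY}, we follow the resolvent along a characteristic. Ours is real and lies just above the spectrum:
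\[
m:=1-\sqrt\kappa,\qquad z_t:=m^{-1}+tm,\qquad G_t:=(z_t-H_t)^{-1},\qquad\Gamma_t:=\kappa G_t .
\]
Note that $z_1=2+\kappa/m$. Let $\cS_t[A]$ be the diagonal matrix with entries $\sum_js_t(i-j)A_{jj}$. It\^o's formula gives
\begin{equation}\label{eq:ito}
\dd\Gamma_t=\kappa^{-1}\Gamma_t(\dd H_t+v_t\,\dd t)\Gamma_t,\qquad v_t:=\cS_t[G_t]-m .
\end{equation}

\medskip
\noindent\textbf{Local norms.}
Let $w(d):=(1+d)^2e^d$. For $R\ge\ell$ define
\begin{align*}
\|A\|_R&:=\sup\,w\big(\dist(I,J)/R'\big)\,\|\one_IA\one_J\|,\\
\tn{A}_R&:=\sup\,w\big(\dist(I,J)/R'\big)\Big(\|\one_IA\one_J\|+\frac{\|\one_IA\one_J\|_2}{(R'\kappa^{3/2})^{1/2}}\Big),\qquad
\langle A\rangle_R:=\sup\frac{|\Tr\one_IA|}{R'\kappa^{3/2}} .
\end{align*}
The suprema are over all $R'\ge R$ and all arcs $I,J$ of length at most $R'$. The number $R'\kappa^{3/2}\ge1$ is the typical number of edge states on such an arc.

All three quantities are non-increasing in $R$ and invariant under $A\mapsto A^*$. Subdividing the arcs and using Schur's test shows that the restriction to $R'=R$ changes them by at most a constant factor. Since $\sum_{j\in\Z}1/(w(|j|)w(|n-j|))\le C/w(|n|)$, we have
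\begin{equation}\label{eq:alg}
\|AA'\|_R\le C\|A\|_R\|A'\|_R,\qquad\tn{AA'}_R\le C\|A\|_R\tn{A'}_R,\qquad\langle AA'\rangle_R\le C\tn{A}_R\tn{A'}_R .
\end{equation}

Call $A$ \emph{$R$-tame} if $\|A\|_R\le e^{L^{10}}$. If $R^+\ge L^{11}R$, the blocks of such a matrix at distance more than $R^+$ are negligible. Therefore
\begin{equation}\label{eq:tame}
\|A\|_{R^+}\le C\|A\|+N^{-10},\qquad\tn{A}_{R^+}\le C\|A\|+C\max_{|I|\le R^+}\frac{\|\one_IA\|_2}{(R^+\kappa^{3/2})^{1/2}}+N^{-10}.
\end{equation}

\medskip
\noindent\textbf{Cutoffs.}
Fix a function $\vartheta:\R\to[0,1]$ of Gevrey class $2$ that vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Put
\[
h:=\frac1{100L},\qquad\theta_b(y):=\vartheta\Big(\frac{y-b}h\Big),\qquad b_k:=\frac14+5hk .
\]
By the Fourier representation, $\|\theta_b(A)-\theta_b(A')\|\le Ch^{-1}\|A-A'\|$ for Hermitian $A,A'$. By Jackson's theorem, for $b\ge1/4$ the functions $\theta_b(y)$ and $\theta_b(y)/y$ are within $N^{-100}$ on $[0,3]$ of real polynomials of degree at most $L^5$. We call these their \emph{polynomial approximants}. If $\|A\|_R\le C$, an approximant evaluated at $A$ has $\|\cdot\|_R$-norm at most $e^{CL^5}$, by \eqref{eq:alg}. Products of boundedly many such matrices are thus $R$-tame.

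\medskip
\noindent\textbf{Concentration inequalities.}
Let $M_t$ be a continuous $N\times N$ matrix martingale with $M_0=0$. Suppose that its row and column quadratic variations $\int\dd M\,\dd M^*$ and $\int\dd M^*\dd M$ have norms bounded by a deterministic $\sigma^2$. Then $\sup_t\|M_t\|\le L\sigma$ w.h.p.\ \cite{BGM}. The same bound holds for a continuous martingale in a Hilbert space whose quadratic variation is at most $\sigma^2$.

Next, let $X$ be Gaussian with a profile $\Sigma$ that has bounded row sums and entries $O(1/W)$. By \cite[Corollary 2.2]{BBvH} and Lehner's formula \cite[Lemma 2.4]{BBvH}, for any deterministic positive vector $(\omega_i)$ we have w.h.p.
\begin{equation}\label{eq:free}
\|X\|\le\max_i\Big(\omega_i^{-1}+\sum_j\Sigma_{ij}\omega_j\Big)+CLW^{-1/4}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:comp}}

Let $k_*$ be the largest $k\ge0$ with $r_k<N$, or $k_*=-1$ if there is none. Put $t_k:=t(r_k)$ for $0\le k\le k_*$, and $t_{k_*+1}:=1$. Note that $k_*<L$, so that $b_k\le1/3$ for $k\le k_*+1$.

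Sample $x$ from the MNS ensemble, independently of $\beta$. Let $\sigma:=(\int_0^{t_0}s_t\,\dd t)^{1/2}$. We start the second matrix at time $t_0$ from
\begin{equation}\label{eq:start}
(H'_{t_0})_{ij}:=\frac{\sigma(x_i-x_j)}{\sigma(i-j)}\,(H_{t_0})_{ij}.
\end{equation}

For the layer $[t_k,t_{k+1})$ we need a smoothed displacement $\bar u$ on $\T$. If $k<k_*$, it is the linear interpolation of $u$ between integer points whose spacings lie in $[r_{k+1}/3,r_{k+1}]$. If $k=k_*$, or if $x$ is not regular, it is the constant $u_1$. Let $\psi_a$ be the diagonal matrix with entries
\[
\psi_a(j):=(1+\partial\bar u(a))^{1/4}\,\phi_{t,a+\bar u(a)}(x_j).
\]
A change of variables in \eqref{eq:conv} gives $\int\psi_a(i)^2\psi_a(j)^2\,\dd a=s_t(x_i-x_j)$. On this layer we set
\begin{equation}\label{eq:flow2}
\dd H_t'=\int_\T\psi_aV_k\,\beta(\dd t,\dd a)\,V_k^*\psi_a,\qquad V_k:=Q_0Q_1\cdots Q_{k-1},\qquad V_0:=1 .
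\end{equation}
At time $t_{k+1}$, for $k<k_*$, we add a Hermitian matrix $F_k$ to $H'$. The feedback $F_k$ and the unitary $Q_k$ will be functions of $x$ and of the noise up to time $t_{k+1}$. We take $H'_t$ to be right-continuous, and put $H':=H_1'$. For $t\in[t_k,t_{k+1})$ define
\[
G_t':=(z_t-H_t')^{-1},\qquad\Gamma_t':=\kappa G_t',\qquad\wt\Gamma_t:=V_k^*\Gamma_t'V_k,\qquad\cR_t:=\wt\Gamma_t-\Gamma_t .
\]

\begin{definition}[Induction hypothesis]
For $0\le k\le k_*$ and a large constant $C_1$, let $\mathsf H_k$ be the event that $z_{t_k}-H'_{t_k}>0$ and
\begin{align}
\tn{\Gamma_{t_k}}_{r_{k+1}}&\le C_1(2-2^{-k}),\label{eq:H1}\\
\tn{\cR_{t_k}}_{r_{k+1}}+\langle\Gamma'_{t_k}-\Gamma_{t_k}\rangle_{r_{k+1}}&\le\delta(2-2^{-k}),\label{eq:H2}\\
\|Q_j-1\|_{r_{j+2}}&\le\Lambda^4\delta\nu_j\qquad(0\le j<k),\label{eq:H3}\\
\|\cR_{t_k}\one(\Gamma_{t_k}\ge b_k)\|&\le\delta\nu_k^2 .\label{eq:H4}
\end{align}
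\end{definition}

The last condition says that $V_k$ intertwines the two edges to second order in $\nu_k$. The proof of Theorem \ref{thm:comp} uses three lemmas. The second and third hold conditionally on $x$, uniformly over regular $x$.

\begin{lemma}[A priori bounds]\label{lem:apriori}
W.h.p., $0<\Gamma_t\le2$ for all $t\in[0,1]$, and
\begin{equation}\label{eq:apriori}
\|v_t\|\le\sqrt\kappa,\qquad\|\cS_t[G_t^2]\|\le2/\sqrt\kappa\qquad\text{for all }t\in(0,1).
\end{equation}
If $k_*\ge0$, then $\Gamma_{t_0}$ is $8r_0$-tame w.h.p.
\end{lemma}

\begin{lemma}[Initial scale]\label{lem:initial}
W.h.p., $z_{t_0}-H'_{t_0}>0$ and $\|\Gamma_{t_0}'-\Gamma_{t_0}\|\le\delta$. If $k_*\ge0$, then $\mathsf H_0$ holds w.h.p.
\end{lemma}

\begin{lemma}[One layer]\label{lem:layer}
Let $0\le k\le k_*$. W.h.p., if $\mathsf H_k$ holds, then so does the following.
\begin{itemize}
\item[(a)] If $k<k_*$, one can choose $Q_k$ and $F_k$ so that $\mathsf H_{k+1}$ holds and
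\begin{equation}\label{eq:cost}
(F_k)_{ij}=0\quad\text{for }|i-j|>r_{k+2},\qquad\frac{r_{k+2}^2}W\|F_k\|_2^2\le\Lambda^C\delta^2\cN .
\end{equation}
\item[(b)] If $k=k_*$, then $|\lambda_i-\lambda_i'|\le\Lambda^C\delta\sqrt W/N$ whenever $\max(\lambda_i,\lambda_i')\ge2-\kappa/2$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
We choose $Q_k,F_k$ as in Lemma \ref{lem:layer} as long as $x$ is regular and the conclusions of the lemmas have held so far. After a failure we put $Q_k=1$ and $F_k=0$. Then \eqref{eq:cost} always holds.

Given $x$, the matrix \eqref{eq:start} is Gaussian with profile $\int_0^{t_0}s_t(x_i-x_j)\,\dd t$. Given $x$ and the past, $V_k\beta V_k^*$ is again a white noise on $[t_k,t_{k+1})$. Hence the increment $\Xi_k$ of \eqref{eq:flow2} over this layer is conditionally Gaussian with profile
\[
\Sigma^{k}_{ij}:=\int_{t_k}^{t_{k+1}}s_t(x_i-x_j)\,\dd t .
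\]
With $F_{-1}:=0$ we have $H'=H'_{t_0}+\sum_{k=0}^{k_*}(\Xi_k+F_{k-1})$. Without the shifts $F_{k-1}$, the spectrum of this sum would have law $\mathbb M$, by Lemma \ref{lem:mns}(i).

For regular $x$ and $|i-j|\le r_{k+2}$, the ranges $r\in[r_{k+2}/2,r_{k+2}]$ give $\Sigma^{k+1}_{ij}\ge cW/r_{k+2}^2$. By the chain rule, convexity and data processing for relative entropy,
\[
\Ent\big(\mathrm{Law}(\lambda')\,\big|\,\mathbb M\big)\le\frac12\sum_{k<k_*}\E\sum_{i,j}\frac{|(F_k)_{ij}|^2}{\Sigma_{ij}^{k+1}}\le L\Lambda^C\delta^2\cN .
\]
This gives \eqref{eq:ent} with $c=\varepsilon/2$.

If $k_*\ge0$, then \eqref{eq:close} follows from Lemma \ref{lem:mns}(ii), Lemma \ref{lem:initial} and at most $L$ applications of Lemma \ref{lem:layer}. If $k_*=-1$, then $t_0=1$ and $N\le r_0$. The eigenvalues of $\Gamma_1$ are $\kappa/(z_1-\lambda_i)$, and they exceed $1/2$ when $\lambda_i\ge2-\kappa/2$. For the indices in \eqref{eq:close}, Lemma \ref{lem:initial} and Weyl's inequality give
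\[
|\lambda_i-\lambda_i'|\le C\delta\kappa\le C\delta\kappa r_0/N=C\delta\Lambda^{B+1/2}\sqrt W/N .
\]
By \eqref{eq:hier}, this proves \eqref{eq:close}.
\end{proof}

\section{Dynamical analysis of one layer: Proof of Lemma \ref{lem:layer}}\label{sec:layer}

We work on the event $\mathsf H_k$, and write $R=r_{k+1}$, $\nu=\nu_k$ and $V=V_k$. The norms $\tn{\cdot}$ and $\langle\cdot\rangle$ are taken at scale $R$ unless another scale is shown. The duration of the layer is
\begin{equation}\label{eq:duration}
t_{k+1}-t_k\le CW/r_k=C\sqrt\kappa\,\nu^2 .
\end{equation}
By \eqref{eq:H3}, \eqref{eq:hier} and \eqref{eq:alg}, every product of consecutive $Q_j$ is within $\delta$ of the identity in $\|\cdot\|_R$. Since $\delta\kappa\nu^2\ge N^{-3}$, errors of size $N^{-10}$ can be absorbed in all bounds below.

Put
\[
\wt\phi_a:=V^*\psi_aV,\qquad\dd\wt H:=\int\wt\phi_a\,\beta(\dd t,\dd a)\,\wt\phi_a,\qquad v_t'(i):=\sum_js_t(x_i-x_j)(G_t')_{jj}-m,\qquad\wt v:=V^*v'V .
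\]
Then \eqref{eq:ito} also holds for the triples $(\Gamma',H',v')$ and $(\wt\Gamma,\wt H,\wt v)$.

\subsection{Estimates for the terms in the evolution equation}

For a family of matrices $f=(f_a)_{a\in\T}$, let $\{f\}$ be the least number such that
\[
\|\one_If_a\one_J\|\le\frac{\{f\}\,R^{-1/2}}{w(\dist(I,a)/R)\,w(\dist(J,a)/R)}
\]
for all $a$ and all arcs $I,J$ of length at most $R$. Multiplying $f$ by a matrix $A$, on either side, increases $\{f\}$ by a factor of at most $C\|A\|_R$.

\begin{lemma}[Martingale terms]\label{lem:mart}
Let $A,A',f,f'$ be predictable, and suppose that $\tn{A}\{f\}\{f'\}\tn{A'}\le\alpha$ for a deterministic $\alpha$. Put
\[
M_t:=\kappa^{-1}\int_{t_k}^t\int_\T Af_a\,\beta(\dd t,\dd a)\,f_a'A' .
\]
Then w.h.p.\ $\tn{M_t}+\langle M_t\rangle\le CL\alpha\nu$ for all $t\in[t_k,t_{k+1}]$. The same holds when all norms are taken at scale $\Lambda R$.
\end{lemma}

\begin{proof}
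Let $n:=R\kappa^{3/2}\ge1$. Fix arcs $I,J$ of length at most $R$, and put $X_a:=\one_IAf_a$ and $Y_a:=f_a'A'\one_J$. Then
\[
\|X_a\|+n^{-1/2}\|X_a\|_2\le\frac{C\tn{A}\{f\}R^{-1/2}}{w(\dist(I,a)/R)},
\]
and $Y_a$ satisfies the analogous bound. The row and column quadratic variations of $\one_IM\one_J$ are
\[
\kappa^{-2}\iint\|Y_a\|_2^2\,X_aX_a^*\,\dd a\,\dd t\qquad\text{and}\qquad\kappa^{-2}\iint\|X_a\|_2^2\,Y_a^*Y_a\,\dd a\,\dd t .
\]
By \eqref{eq:duration}, their norms are at most
\[
\frac{C\kappa^{-2}\cdot\sqrt\kappa\,\nu^2\cdot\alpha^2nR^{-1}}{w(\dist(I,J)/R)^2}=\frac{C\alpha^2\nu^2}{w(\dist(I,J)/R)^2}.
\]
The quadratic variation in the Hilbert--Schmidt norm is at most $n$ times this bound. For $I=J$, the quadratic variation of $\Tr\one_IM$ is $\kappa^{-2}\iint\|Y_aX_a\|_2^2\le C\alpha^2\nu^2$. The martingale inequalities of Section \ref{sec:comp} and a union bound over $I,J$ finish the proof. The value of $R$ played no role.
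\end{proof}

\begin{lemma}[Noise coefficients]\label{lem:coef}
We have
\[
\{\phi\}+\{\wt\phi\}\le C\Lambda^{1/2},\qquad\{\psi V-\phi\}\le\Lambda^C\delta,\qquad\{\wt\phi-\phi\}\le\Lambda^C\delta\nu .
\]
\end{lemma}

\begin{proof}
On this layer, either $R/\Lambda\le r(t)\le R$, or $R/\Lambda\le N\le R\le r(t)$. In both cases
\begin{equation}\label{eq:bump}
|\partial^l\phi_{t,a}(x)|\le C(\Lambda/R)^{l+1/2}e^{-10|x-a|/R},\qquad l=0,1 .
\end{equation}
This bounds $\{\phi\}$. By \eqref{eq:regular},
\[
|\partial\bar u|\le CL^3(RW)^{-1/2},\qquad|u_j-\bar u(a)|\le CL^3\big((R+|j-a|)/W\big)^{1/2}.
\]
Together with \eqref{eq:bump}, this gives $\{\psi-\phi\}\le\Lambda^C(RW)^{-1/2}\le\Lambda^C\nu/W$. The bounds on $\{\wt\phi\}$ and $\{\psi V-\phi\}$ follow.

For the last bound, write $\wt\phi_a-\phi_a=V^*(\psi_a-\phi_a)V+V^*[\phi_a,V]$. We claim that for $r=r_{j+2}$ with $j<k$,
\begin{equation}\label{eq:comm}
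\{[\phi,A]\}\le\Lambda^C(r/R)\|A\|_r .
\end{equation}
This is clear if $r=R$. Otherwise $r\le R/\Lambda$. Divide $\Z_N$ into arcs of length between $r/3$ and $r$, and let $I',J'$ be two of them at distance $d$. The norm of $\one_{I'}[\phi_a,A]\one_{J'}$ is at most $2\|A\|_r/w(d/r)$ times the oscillation of $\phi_a$ on $I'\cup J'$. By \eqref{eq:bump}, this oscillation is at most
\[
\Lambda^CR^{-3/2}(r+d)\,e^{20d/R}\,e^{-5\dist(I',a)/R}\,e^{-5\dist(J',a)/R}.
\]
Summing over $I',J'$ by Schur's test proves \eqref{eq:comm}. The Leibniz rule and \eqref{eq:H3} now give
\[
\{[\phi,V]\}\le\Lambda^C\sum_{j<k}\frac{r_{j+2}}{r_{k+1}}\,\delta\nu_j\le\Lambda^C\delta\nu\sum_{j<k}\Lambda^{-(k-j)/2}\le\Lambda^C\delta\nu .\qedhere
\]
\end{proof}

We stop all processes at the first time $t\ge t_k$ at which one of the bounds
\begin{equation}\label{eq:stop}
\tn{\Gamma_t}\le3C_1,\qquad\tn{\cR_t}+\langle\Gamma_t'-\Gamma_t\rangle\le3\delta,\qquad\|v_t\|\le\sqrt\kappa
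\end{equation}
fails. Before this time we also have $\tn{\Gamma_t'-\Gamma_t}\le C\delta$, because $\Gamma'=V\wt\Gamma V^*$.

\begin{lemma}[Drift terms]\label{lem:drift}
Under \eqref{eq:stop}, $\|v_t'-v_t\|_R+\|\wt v_t-v_t\|_R\le\Lambda^C\delta\sqrt\kappa$.
\end{lemma}

\begin{proof}
The $i$-th entry of the diagonal matrix $v'-v$ is
\[
\sum_j\big[s_t(x_i-x_j)-s_t(i-j)\big]G'_{jj}+\sum_js_t(i-j)(G'-G)_{jj}.
\]
We have $|\partial^ls_t(x)|\le\Lambda^CR^{-l-1}e^{-2|x|/R}$ for $l=0,1$. By \eqref{eq:regular}, the bracket in the first sum is therefore at most $\Lambda^C(WR)^{-1}e^{-|i-j|/R}$. For $|I|\le R$ we have $\sum_{j\in I}|G'_{jj}|\le C\sqrt R\,\|\one_IG'\|_2\le CR\kappa^{-1/4}$. Hence the first sum is at most $\Lambda^CW^{-3/4}\le\delta\sqrt\kappa$.

For the second sum, \eqref{eq:stop} gives $|\Tr\one_I(G'-G)|\le3\delta R\sqrt\kappa$ whenever $|I|\le R$. Summation by parts on arcs of length $R$ then bounds the sum by $\Lambda^C\delta\sqrt\kappa$. Finally, $\wt v-v=V^*(v'-v)V+(V^*vV-v)$, and $\|V-1\|_R\le\delta$.
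\end{proof}

\subsection{Step 1: First-order bounds}

Subtracting the equations for $\wt\Gamma$ and $\Gamma$ gives
\begin{equation}\label{eq:dR}
\cR_t-\cR_{t_k}=\kappa^{-1}\int_{t_k}^t\big(\cR\,\dd\wt H\,\wt\Gamma+\Gamma\,\dd\wt H\,\cR\big)+\mathcal E_t,
\end{equation}
where
\[
\mathcal E_t:=\kappa^{-1}\int_{t_k}^t\Gamma(\dd\wt H-\dd H)\Gamma+\kappa^{-1}\int_{t_k}^t\big(\wt\Gamma\wt v\wt\Gamma-\Gamma v\Gamma\big)\,\dd t .
\]
The first term of $\mathcal E_t$ is a sum of two martingales as in Lemma \ref{lem:mart}, each containing a factor $\wt\phi-\phi$. The second is controlled by Lemma \ref{lem:drift} and \eqref{eq:duration}. Thus w.h.p.
\begin{equation}\label{eq:E}
\tn{\mathcal E_t}\le\Lambda^C\delta\nu^2 .
\end{equation}
We apply Lemma \ref{lem:mart} to \eqref{eq:ito} with $\alpha=C\Lambda$, and to \eqref{eq:dR} with $\alpha=C\Lambda\delta$. Using \eqref{eq:hier}, we obtain
\begin{equation}\label{eq:first}
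\tn{\Gamma_t-\Gamma_{t_k}}\le\Lambda^2\nu,\qquad\tn{\cR_t-\cR_{t_k}}\le\Lambda^2\delta\nu .
\end{equation}

Next subtract the equations for $\Gamma'$ and $\Gamma$. Each martingale term contains a factor $\Gamma'-\Gamma$ or $\psi V-\phi$, or its adjoint. Each drift term contains $\Gamma'-\Gamma$ or $v'-v$. Lemmas \ref{lem:mart}--\ref{lem:drift} and the last inequality in \eqref{eq:alg} give
\begin{equation}\label{eq:trace}
\big\langle(\Gamma_t'-\Gamma_t)-(\Gamma_{t_k}'-\Gamma_{t_k})\big\rangle\le\Lambda^C\delta\nu .
\end{equation}
By \eqref{eq:hier} and Lemma \ref{lem:apriori}, w.h.p.\ the processes are not stopped before time $t_{k+1}$. In particular $z_t-H_t'$ stays invertible, and hence positive.

\subsection{Step 2: Second-order bound at the edge}

Let $\Theta:=\theta_{b_k}(\Gamma_{t_k})$. By \eqref{eq:H4} and \eqref{eq:first}, $\|\cR_t\Theta\|\le2\Lambda^2\delta\nu$. We claim that w.h.p.
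\begin{equation}\label{eq:second}
\|\Theta\cR_t\Theta\|\le\Lambda^C\delta\nu^2 .
\end{equation}
To prove this, we may replace $\Theta$ by $\Gamma_{t_k}P$, where $P$ is the polynomial approximant of $\theta_{b_k}(y)/y$ evaluated at $\Gamma_{t_k}$. By \eqref{eq:tame} and \eqref{eq:H4},
\[
\|\Theta\|_{\Lambda R}\le C,\qquad\|P\cR_{t_k}\|_{\Lambda R}\le C\delta\nu^2 .
\]
Write $\Theta\cR_t=\Theta(\cR_t-\cR_{t_k})+\Gamma_{t_k}P\cR_{t_k}$. Then $\tn{\Theta\cR_t}_{\Lambda R}\le C\Lambda^2\delta\nu$ up to the first time at which \eqref{eq:first} fails.

Now multiply \eqref{eq:dR} by $\Theta$ on both sides. The two martingale terms contain the factors $\Theta\cR$ and $\cR\Theta$, respectively. Lemma \ref{lem:mart} at scale $\Lambda R$ applies to them with $\alpha=\Lambda^C\delta\nu$. The initial value is bounded by \eqref{eq:H4}, and the remainder by \eqref{eq:E}. This proves \eqref{eq:second}.

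For the rest of the section, $\Gamma,\wt\Gamma,\cR$ denote the values at the end of the layer, before the feedback is added. The spectra of $\Gamma$ and $\wt\Gamma$ lie in $(0,3]$. Put
\[
b:=b_k+h,\qquad\Pi:=\one(\Gamma\ge b),\qquad\wt\Pi:=\one(\wt\Gamma\ge b+h),\qquad\alpha:=\Lambda^3\delta\nu .
\]
Since $\Pi=\theta_{b_k}(\Gamma)\Pi$, \eqref{eq:first} gives $\|\Pi-\Theta\Pi\|\le CL\Lambda^2\nu$. We combine this with \eqref{eq:second}, the bound on $\cR\Theta$, and $\|\cR\|\le3\delta$. The result is
\begin{equation}\label{eq:Pi}
\|\cR\Pi\|\le\alpha,\qquad\|\Pi\cR\Pi\|\le\Lambda^C\delta\nu^2 .
\end{equation}

Recall the Davis--Kahan inequality \cite{DK}. Let $P_1$ and $P_2$ be spectral projections of $\Gamma$ and $\wt\Gamma$ onto two half-lines at distance $h$ from each other. Then $\|P_1P_2\|\le\|P_1\cR P_2\|/h$. For $X:=(1-\Pi)\wt\Pi$ this gives $h\|X\|\le\|\cR\wt\Pi\|\le\alpha+3\delta\|X\|$, so that $\|X\|\le2\alpha/h$. Writing $\wt\Pi=\Pi\wt\Pi+X$, we deduce
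\begin{equation}\label{eq:Pit}
\|\cR\wt\Pi\|\le2\alpha,\qquad\|\wt\Pi\cR\wt\Pi\|\le\Lambda^C\delta\nu^2 .
\end{equation}

This proves part (b) of the lemma. Indeed, let $k=k_*$, and suppose that the $i$-th eigenvalue of $\Gamma$ or of $\wt\Gamma$ is at least $1/2$. By Weyl's inequality, both exceed $b+h$. Apply the min-max principle to $\wt\Gamma$ with the span of the top $i$ eigenvectors of $\Gamma$, and then with the roles exchanged. By \eqref{eq:Pi} and \eqref{eq:Pit}, the two $i$-th eigenvalues differ by at most $\Lambda^C\delta\nu^2$. Hence $|\lambda_i-\lambda_i'|\le\Lambda^C\delta\kappa\nu^2$. It remains to note that $\kappa\nu^2\le\Lambda\kappa\ell/N=\Lambda^{3/2}\sqrt W/N$.

\subsection{Step 3: The rotation and the feedback}

Let $k<k_*$, and note that $b+4h=b_{k+1}$. Define
\[
\wt\Theta:=\theta_{b+h}(\wt\Gamma),\qquad T:=(1-\wt\Theta)\,\theta_{b+3h}(\Gamma),\qquad\Pi_+:=\one(\Gamma\ge b_{k+1}),
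\]
and
\begin{equation}\label{eq:QF}
Q:=e^{T^*-T},\qquad\wt F:=-\kappa\,\wt\Gamma^{-1}\wt\Theta\,\cR\,\wt\Theta\,\wt\Gamma^{-1},\qquad F:=V\wt FV^* .
\end{equation}
Adding $F$ to $H'$ replaces $\wt\Gamma$ by
\begin{equation}\label{eq:hat}
\widehat\Gamma:=(\wt\Gamma^{-1}-\wt F/\kappa)^{-1}=\wt\Gamma-\wt\Theta\cR\wt\Theta+O(\alpha^2),
\end{equation}
which is positive. Here $O(\cdot)$ refers to the operator norm.

The Davis--Kahan inequality and \eqref{eq:Pi} give $\|\one(\wt\Gamma\le b+2h)\one(\Gamma\ge b+3h)\|\le\alpha/h$. Hence $\|T\|\le\alpha/h$. The product $T^*\Pi_+=\theta_{b+3h}(\Gamma)(1-\wt\Theta)\Pi_+$ contains this small factor twice, so $\|T^*\Pi_+\|\le\alpha^2/h^2$. Therefore
\[
Q\Pi_+=\Pi_+-T\Pi_++O(\alpha^2/h^2)=\wt\Theta\Pi_++O(\alpha^2/h^2).
\]
Since $\wt\Theta$ commutes with $\wt\Gamma$ and $\Pi_+$ commutes with $\Gamma$, it follows that
\[
(\wt\Gamma Q-Q\Gamma)\Pi_+=\wt\Theta\cR\Pi_++O(\alpha^2/h^2).
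\]
On the other hand, $\|\wt\Theta\cR\|\le2\alpha$ and $\wt\Theta Q\Pi_+=\Pi_++O(\alpha/h)$. Thus $\wt\Theta\cR\wt\Theta Q\Pi_+=\wt\Theta\cR\Pi_++O(\alpha^2/h)$. By \eqref{eq:hat} the two main terms cancel, and
\begin{equation}\label{eq:realign}
\|(Q^*\widehat\Gamma Q-\Gamma)\Pi_+\|\le C\alpha^2/h^2\le\Lambda^7\delta^2\nu^2\le\tfrac12\delta\nu_{k+1}^2 .
\end{equation}

By \eqref{eq:Pit}, $\|F\|\le\Lambda^C\delta\kappa\nu^2$. Also $\operatorname{rank}F\le\operatorname{rank}\wt\Pi\le16\|\wt\Gamma\|_2^2\le CN\kappa^{3/2}$. Since $r_k\nu^2=\ell$ and $\kappa^2\ell^2=\Lambda W$, we obtain
\begin{equation}\label{eq:cost2}
\frac{r_{k+2}^2}W\|F\|_2^2\le\Lambda^C\delta^2\,\frac{\kappa^2\ell^2}W\,N\kappa^{3/2}\le\Lambda^C\delta^2\cN .
\end{equation}

It remains to make these matrices local. In the definitions of $T$ and $\wt F$, replace the functions of $\Gamma$ and $\wt\Gamma$ by their polynomial approximants. Then $T$ and $F$ are $R$-tame. Next set the entries of $F$ with $|i-j|>\Lambda R$ to zero. These operations change $T$ and $F$ by $O(N^{-50})$ in norm. We take the resulting matrices $Q$ and $F$ as $Q_k$ and $F_k$. Then \eqref{eq:cost} follows from \eqref{eq:cost2}, and \eqref{eq:H4} for $k+1$ follows from \eqref{eq:realign}.

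By \eqref{eq:tame} and \eqref{eq:alg},
\[
\|Q_k-1\|_{\Lambda R}\le C\alpha/h\le\Lambda^4\delta\nu,\qquad\|F_k\|_{\Lambda R}\le\Lambda^C\delta\kappa\nu^2 .
\]
The first bound is \eqref{eq:H3} for $j=k$. The feedback changes $\Gamma'$ by $\sum_{n\ge1}\Gamma'(\kappa^{-1}F_k\Gamma')^n$. By \eqref{eq:alg}, this change is at most $\Lambda^C\delta\nu^2$ in both $\tn{\cdot}_{\Lambda R}$ and $\langle\cdot\rangle_{\Lambda R}$. Conjugation by $Q_k$ changes $\widehat\Gamma$ by at most $\Lambda^C\delta\nu$ in $\tn{\cdot}_{\Lambda R}$, and does not affect $\Gamma'$. We add these increments to those in \eqref{eq:first} and \eqref{eq:trace}. By \eqref{eq:hier} and the monotonicity of the norms in the scale, \eqref{eq:H1} and \eqref{eq:H2} hold for $k+1$. This proves part (a). \qed

\section{The initial scale: Proof of Lemma \ref{lem:initial}}\label{sec:initial}

In this section all matrices are taken at time $t_0$, and $D:=H'-H$. The norm of $D$ is about $1/W$, which is comparable to the edge window. We gain a further power of $W$ by showing that even a large multiple of $D$ hardly moves the edge.

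\subsection{A quadratic form bound}

For $l=1,2$, differentiating the Gaussian mixture gives
\[
|\partial^l(\sigma^2)(x)|\le C\int r^{-l}p_{2r}(x)\,\varpi(\dd r)\le\frac{CW}{(W+|x|)^{2+l}}.
\]
By Cauchy--Schwarz, $|\partial\sigma(x)|^2$ satisfies the same bound with $l=2$. Put
\[
\Delta_{ij}:=\sigma(x_i-x_j)-\sigma(i-j),\qquad\mathcal D_{ij}:=\sigma^2(x_i-x_j)-\sigma^2(i-j),\qquad\varrho_i:=\sum_j\mathcal D_{ij}.
\]
Taylor's formula and \eqref{eq:regular} give
\begin{equation}\label{eq:taylor}
\Delta_{ij}^2\le\frac{CL^6}{(W+|i-j|)^3},\qquad\sum_j|\mathcal D_{ij}|\le\frac{CL^3}W,\qquad\varrho_i=\sum_j\partial(\sigma^2)(i-j)\,(u_i-u_j)+O\Big(\frac{L^6}{W^2}\Big).
\end{equation}

The row sums $\varrho$ become smaller after averaging. Let $n:=\lceil W^{1/15}\rceil$. By Poisson summation, $S^n$ equals the periodized Cauchy kernel of width $nW$, up to an error $O(ne^{-\pi W})$ in each entry. By \eqref{eq:regular},
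\[
|(S^nu)_{i+1}-(S^nu)_i|\le CL^3\sum_{d\ge0}\frac{nW}{(nW+d)^3}\Big(1+\frac dW\Big)^{1/2}\le\frac{CL^3}{W\sqrt n}.
\]
The linear map of $u$ in the last formula of \eqref{eq:taylor} is circulant, so it commutes with $S$. Since $\sum_j|j|\,|\partial(\sigma^2)(j)|\le C$, we conclude that
\begin{equation}\label{eq:avg}
\|S^n\varrho\|_\infty\le CL^3/(W\sqrt n).
\end{equation}

Let $y:=W^{4/5}$. The matrices $H\pm yD$ are Gaussian, with profiles
\[
\Sigma^\pm_{ij}=\big(\sigma(i-j)\pm y\Delta_{ij}\big)^2\le S_{ij}\pm y\mathcal D_{ij}+2y^2\Delta_{ij}^2 .
\]
These profiles have bounded row sums and entries $O(1/W)$. We use \eqref{eq:free} with $\omega=1+g$, where $g:=\pm y\sum_{l=0}^{n-1}S^l\varrho$. Here $\|g\|_\infty\le CL^3yn/W=o(1)$ and $Sg-g\pm y\varrho=\pm yS^n\varrho$. Therefore
\[
\omega_i^{-1}+\sum_j\Sigma^\pm_{ij}\omega_j\le2+y\|S^n\varrho\|_\infty+C(L^3yn/W)^2\le2+CL^6W^{-7/30}.
\]
Thus $H\pm yD\le2+CL^6W^{-7/30}$ w.h.p. Moreover $2-z_{t_0}\le1-t_0\le\sqrt\kappa$. With $\zeta:=W^{-1/32}$, we arrive at
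\begin{equation}\label{eq:form}
\pm D\le y^{-1}(z_{t_0}-H)+\zeta/W .
\end{equation}

\subsection{Verification of the induction hypothesis}

Put $Y:=y^{-1}+\zeta G/W$. By Lemma \ref{lem:apriori}, $0<Y\le\zeta$. The bound \eqref{eq:form} says that $\pm G^{1/2}DG^{1/2}\le Y$. Hence $z_{t_0}-H'>0$, and the operator monotonicity of the inverse gives
\begin{equation}\label{eq:GY}
\pm(G'-G)\le2GY .
\end{equation}
In particular $\|\Gamma'-\Gamma\|\le4\zeta\le\delta\nu_0^2$, by \eqref{eq:hier}. This proves the first assertion of the lemma, and also \eqref{eq:H4} for $k=0$.

Now let $k_*\ge0$, and let $I$ be an arc of length at most $r_1$. Since $s_{t_0}(x)\ge c/r_0$ for $|x|\le r_0$, \eqref{eq:apriori} gives $\Tr\one_IG^2\le Cr_1\kappa^{-1/2}$. With the tameness of $\Gamma$ and \eqref{eq:tame}, this proves \eqref{eq:H1}. By Cauchy--Schwarz, $\Tr\one_IG\le Cr_1\kappa^{-1/4}$. Therefore
\[
\Tr\one_IGY\le Cr_1\big(y^{-1}\kappa^{-1/4}+\zeta W^{-1}\kappa^{-1/2}\big)\le C\zeta r_1\sqrt\kappa .
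\]
By \eqref{eq:GY}, $G'-G=(GY)^{1/2}X(GY)^{1/2}$ for some $X$ with $\|X\|\le2$. It follows that
\begin{equation}\label{eq:initHS}
|\Tr\one_I(\Gamma'-\Gamma)|\le C\zeta r_1\kappa^{3/2},\qquad\|\one_I(\Gamma'-\Gamma)\|_2^2\le4\kappa^2\|GY\|\Tr\one_IGY\le C\zeta^2r_1\kappa^{3/2}.
\end{equation}

Finally we check that $\Gamma'$ is tame. The matrix $D$ is Gaussian with profile $\Delta_{ij}^2$, so $\|D\|\le CL^4/W$ w.h.p.\ by \eqref{eq:taylor} and the matrix martingale inequality. It is also $8r_0$-tame w.h.p., because $\sigma$ has Gaussian decay on the scale $r_0$. Let $R_0:=\Lambda^{1/2}r_0$. Then \eqref{eq:tame} gives $\|\Gamma\|_{R_0}\le C$ and $\|DG\|_{R_0}\le CL^4/\Lambda$. Hence $\Gamma'=\Gamma(1-DG)^{-1}$ satisfies $\|\Gamma'\|_{R_0}\le C$.

We can now apply \eqref{eq:tame} to $\Gamma'-\Gamma$ with $R^+=r_1$. Together with \eqref{eq:initHS}, it bounds the left side of \eqref{eq:H2} by $C\zeta\le\delta$. Condition \eqref{eq:H3} is empty for $k=0$. \qed

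\section{Graphical tools and a local law: Proof of Lemma \ref{lem:apriori}}\label{sec:apriori}

\subsection{A weighted moment bound}

The following estimate is in the spirit of the diagram bounds of \cite{Sod,LZ}. We use the decomposition of a one-face map into a scheme and a forest, as in \cite{CMS}. The weight $e^{a|i-j|}$ will give the spatial decay of the resolvent. We write $\|A\|_{\max}:=\max_{i,j}|A_{ij}|$.

\begin{lemma}\label{lem:moment}
There is a constant $c_0>0$ with the following property. Let $X$ be Gaussian with a symmetric stochastic profile $P$. Let $K\in\mathbb N$, $\eta:=K^{-1/2}$ and $a\ge0$. Suppose that
\[
\mathfrak b:=\sum_{n\ge1}e^{-\eta n}\|P^n\|_{\max}\le\frac{c_0}K,\qquad\max_i\sum_jP_{ij}e^{a|i-j|}\le e^\eta .
\]
Then for $1\le l\le K$,
\begin{equation}\label{eq:moment}
\sum_{i,j}e^{a|i-j|}\,\E|(X^l)_{ij}|^2\le CNK^24^l .
\end{equation}
\end{lemma}

\begin{proof}
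By Wick's formula, the left side is a sum over the orientable gluings of a $2l$-gon, that is, over rooted one-face maps with $l$ edges. Let $o,o'$ be the vertices at the corners $0$ and $l$ of the polygon. A map contributes the sum, over all labelings $(i_v)$ of its vertices by $\Z_N$, of
\[
e^{a|i_o-i_{o'}|}\prod_{\text{edges }vv'}P_{i_vi_{v'}} .
\]

Repeatedly delete the leaves other than $o,o'$. This does not change the contribution, because $P$ is stochastic. The maps that reduce to a single vertex are trees, and contribute at most $N4^l$ in total. Otherwise the reduced map has $n\ge1$ edges. The original map is recovered by attaching a plane tree in each of its $2n$ corners and choosing a root. The number of ways to do this is at most
\begin{equation}\label{eq:forest}
2l\cdot\frac nl\binom{2l}{l-n}\le2K4^le^{-n^2/K}.
\end{equation}

Next erase the vertices of degree two other than $o,o'$. This gives the \emph{scheme}, whose edges $e$ have lengths $n_e\ge1$ with sum $n$. If it has genus $g$ and $\mathsf v$ vertices, then it has $\mathsf v-1+2g$ edges. All vertices other than $o,o'$ have degree at least three. Hence $\mathsf v\le4g+2$, and there are at most $6g+1$ edges.

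Let $\epsilon_g(j)$ be the number of rooted one-face maps of genus $g$ with $j$ edges. The Harer--Zagier recursion \cite{HZ} implies $\epsilon_g(j)\le4\epsilon_g(j-1)+4j^2\epsilon_{g-1}(j-2)$. By induction, $\epsilon_g(j)\le4^jj^{3g}/g!$. Thus there are at most $C^{g+1}g^{2g}$ schemes of genus $g$, including the choice of $o'$. Here and below, powers with exponent $g=0$ equal $1$.

Choose a spanning tree $\mathcal T$ of the scheme. Bound the factors of the $2g$ edges outside $\mathcal T$ by $\|P^{n_e}\|_{\max}$. Bound $|i_o-i_{o'}|$ by the sum of the label distances along the edges of $\mathcal T$. The contribution of the map is then at most $Ne^{\eta n}\prod_{e\notin\mathcal T}\|P^{n_e}\|_{\max}$. With $\eta':=\max(\eta,g/n)\le1$, we have
\[
\sum_{\sum n_e=n}\ \prod_{e\notin\mathcal T}\|P^{n_e}\|_{\max}\le e^{\eta'n}(\eta')^{-4g-1}\mathfrak b^{2g}\le\sqrt K\,e^{\eta n+g}(n/g)^{4g}\mathfrak b^{2g}.
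\]
Since $\sum_g(Cn^2\mathfrak b/g)^{2g}\le e^{C'n^2\mathfrak b}$, these bounds and \eqref{eq:forest} give a total of at most
\[
N4^l+CNK^{3/2}4^l\sum_{n\ge1}\exp\Big(-\frac{n^2}K+\frac{2n}{\sqrt K}+\frac{Cc_0n^2}K\Big).
\]
For small $c_0$ this proves \eqref{eq:moment}.
\end{proof}

\subsection{Norm bound and spatial decay}

Put $\gamma_t:=1-tm^2\asymp1-t+\sqrt\kappa$. Then $z_t-2\sqrt t=(1-m\sqrt t)^2/m\ge\gamma_t^2/4$. We claim that w.h.p.
\begin{equation}\label{eq:norm}
\|H_t\|\le2\sqrt t+\gamma_t^2/L\qquad\text{for all }t\in[0,1].
\end{equation}
Since $\gamma_t\ge(2-o(1))\sqrt\kappa$, this implies $0<G_t\le5\gamma_t^{-2}$ and $\Gamma_t\le2$. By the continuity of $H_t$, it suffices to prove the claim with $2L$ in place of $L$ at each point of an $N^{-10}$-net.

If $r(t)\le W$, then $\gamma_t\ge c$ and the claim follows from \eqref{eq:free}. Let $r=r(t)\in[W,\infty]$, and let $P$ be the profile of $H_t/\sqrt t$. It is circulant, and its eigenvalues $\widehat P(p)$, for $p\in\frac{2\pi}N\Z\cap(-\pi,\pi]$, lie in $[0,1]$. They satisfy
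\[
1-\widehat P(p)\ge c\int_{W/2}^r\min(1,\tau^2p^2)\,\frac{W\,\dd\tau}{\tau^2}\ge c\min(1,W|p|,Wrp^2).
\]
Take $K:=\lceil L^4\gamma_t^{-2}\rceil$, so that $\eta\asymp\gamma_t/L^2$. We have $\|P^n\|_{\max}=N^{-1}\sum_p\widehat P(p)^n$. We sum separately over $|p|\ge1/W$, over $1/r\le|p|<1/W$, and over $|p|<1/r$, treating $p=0$ on its own. This gives
\[
\mathfrak b=\frac1N\sum_p\frac{\widehat P(p)}{e^\eta-\widehat P(p)}\le CP_{00}+\frac{CL}W+\frac C{\sqrt{\eta Wr}}+\frac C{N\eta}\le\frac{CL^2}W .
\]
In the last step we used $\gamma_t\ge cW/r$ and $N\gamma_t\ge W$. Hence $K\mathfrak b\le CL^6/\Lambda=o(1)$. Lemma \ref{lem:moment} with $a=0$ and Markov's inequality show that $\|H_t\|>2\sqrt t+\gamma_t^2/(2L)$ has probability at most $N^Ce^{-cL^3}$. This proves \eqref{eq:norm}.

If $k_*\ge0$ and $t=t_0$, we may take $a=1/r_0$, because
\[
\sum_jP_{0j}(e^{a|j|}-1)\le CLW/r_0=CL\Lambda^{-B}\sqrt\kappa\le\eta .
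\]
Let $A:=H_{t_0}/z_{t_0}$. By \eqref{eq:moment}, w.h.p.\ $|(A^l)_{ij}|\le e^{L^2-|i-j|/(2r_0)}$ for all $l\le K$ and all $i,j$. By \eqref{eq:norm}, also $\|A^K\|\le e^{-cL^4}$. The geometric mean of these two entrywise bounds gives $\|A^K\|_{8r_0}=o(1)$. Therefore
\[
G_{t_0}=z_{t_0}^{-1}(1+A+\dots+A^{K-1})(1-A^K)^{-1}
\]
is $8r_0$-tame, and so is $\Gamma_{t_0}$.

\subsection{The local law}

We prove \eqref{eq:apriori} by a Gr\"onwall argument along the characteristic, similar to the edge analysis in \cite{AH}. Let $\mathcal K_t$ be the set of probability vectors $s_{t'}(i-\cdot)$ with $t\le t'<1$ and $i\in\Z_N$. Put
\[
\mathsf V_t:=\sup_{f\in\mathcal K_t}|\Tr fG_t-m|,\qquad\mathsf U_t:=\sup_{f\in\mathcal K_t}\Tr fG_t^2,\qquad\bar{\mathsf U}_t:=\frac{m^2}{\gamma_t}.
\]
Then $\|v_t\|\le\mathsf V_t$ and $\|\cS_t[G_t^2]\|\le\mathsf U_t$. Moreover $\partial_t\bar{\mathsf U}_t=\bar{\mathsf U}_t^2$ and $\int_\tau^t\bar{\mathsf U}=\log(\gamma_\tau/\gamma_t)$. We stop when \eqref{eq:norm} fails or when $\mathsf U_t$ reaches $(1+1/L)\bar{\mathsf U}_t$. By It\^o's formula,
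\begin{align*}
\dd G&=G\,\dd H\,G+GvG\,\dd t,\\
\dd(G^2)&=G^2\,\dd H\,G+G\,\dd H\,G^2+\big(G^2vG+GvG^2+G\,\cS_t[G^2]\,G\big)\,\dd t .
\end{align*}

For $f\in\mathcal K_t$ and $\tau\le t$, the entries of $f$ are at most $Cs_\tau(0)$. The quadratic variation of $\Tr(A\,\dd H_\tau)$ is at most $s_\tau(0)\|A\|_2^2\,\dd\tau$. Also
\[
\|G_\tau fG_\tau\|_2^2\le Cs_\tau(0)\|G_\tau\|^2\,\mathsf U_\tau\le Cs_\tau(0)\gamma_\tau^{-5}.
\]
When $r(\tau)\ge W$, we have $s_\tau(0)\le C/r(\tau)+C/N\le C\gamma_\tau/W$. The integral of $s_\tau(0)^2$ over the times with $r(\tau)\le W$ is $O(W^{-2})$. Hence the martingale parts of $\Tr fG_t$ and $\Tr fG_t^2$ have quadratic variations at most $CW^{-2}\gamma_t^{-2}$ and $CW^{-2}\gamma_t^{-6}$, respectively.

By a net argument in $t$ and $f$, w.h.p.\ we have, up to the stopping time,
\begin{align}
\mathsf V_t&\le\frac{L^2}{W\gamma_t}+\int_0^t\mathsf U_\tau\mathsf V_\tau\,\dd\tau,\label{eq:V}\\
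\mathsf U_t&\le m^2+\frac{L^2}{W\gamma_t^3}+\int_0^t\big(\mathsf U_\tau^2+2\|G_\tau\|\,\mathsf U_\tau\mathsf V_\tau\big)\,\dd\tau .\label{eq:U}
\end{align}
Since $(\gamma_\tau/\gamma_t)^{1/L}\le C$, Gr\"onwall's inequality applied to \eqref{eq:V} gives $\mathsf V_t\le CL^3/(W\gamma_t)\le\sqrt\kappa$. Inserting this in \eqref{eq:U}, we find that $e_t:=(\mathsf U_t-\bar{\mathsf U}_t)_+$ satisfies
\[
e_t\le\frac{CL^3}{W\gamma_t^3}+\Big(2+\frac1L\Big)\int_0^t\bar{\mathsf U}_\tau e_\tau\,\dd\tau .
\]
A second application of Gr\"onwall's inequality gives $e_t\le CL^3/(W\gamma_t^3)\le CL^3\Lambda^{-1}\bar{\mathsf U}_t$. Thus w.h.p.\ the process is never stopped, and \eqref{eq:apriori} follows. \qed

\appendix

\section{The MNS ensemble: Proof of Lemma \ref{lem:mns}}\label{sec:mns}

\subsection{Free fermion representation}

Put $e_j:=e^{2\pi\ii x_j/N}$. In an eigenbasis of $U$,
\[
\Tr(M-qUMU^*)^2=\sum_{i,j}|1-qe_i\bar e_j|^2|M_{ij}|^2 .
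\]
With \eqref{eq:s}, this proves (i). Integrating out $M$, and using the formulas of Weyl, Cauchy and Cauchy--Binet, we see that the density of $x$ is proportional to
\begin{equation}\label{eq:xlaw}
\prod_{i<j}\frac{|e_i-e_j|^2}{|1-qe_i\bar e_j|^2}\ \propto\ \det\Big[\frac1{1-qe_i\bar e_j}\Big]=\sum_Aq^{\Sigma A}\,\big|\det[e_j^n]_{j,\,n\in A}\big|^2 .
\end{equation}
Here $A$ runs over the $N$-element subsets of $\{0,1,\dots\}$, and $\Sigma A$ is the sum of the elements of $A$.

Now integrate out $U$ instead. Let $\mathfrak h_n$ be the orthonormal Hermite functions for the weight $e^{-ZN\lambda^2/2}$. By the Harish-Chandra--Itzykson--Zuber formula and Mehler's formula, the density of $\mathbb M$ is proportional to
\begin{equation}\label{eq:lamlaw}
\det\Big[\sum_{n\ge0}q^n\mathfrak h_n(\lambda_i)\mathfrak h_n(\lambda_j)\Big]=\sum_Aq^{\Sigma A}\big(\det[\mathfrak h_n(\lambda_j)]_{j,\,n\in A}\big)^2 .
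\end{equation}
Both laws are therefore mixtures of projection determinantal processes, with the same mixing law for $A$. This law is obtained by including each $n$ independently with probability
\[
\pi_n:=\big(1+q^{N-n-1/2}\big)^{-1},
\]
and then conditioning on $|A|=N$. Let $\mathcal X$ be the unconditioned mixture in \eqref{eq:lamlaw}. It is determinantal with kernel $\sum_n\pi_n\mathfrak h_n(\lambda)\mathfrak h_n(\lambda')$.

By Euler's identity, $\mathbb P(|A|=N+j)$ is proportional to $q^{j^2/2}/\prod_{n=1}^{N+j}(1-q^n)$. Since $\sum_{n>N}q^n\le Ne^{-2\pi W}=o(1)$, we get
\[
\mathbb P(|A|=N)^{-1}\le2\sum_{j\in\Z}q^{j^2/2}\le C\sqrt{N/W}\le N .
\]
This proves (iii).

\subsection{Regularity of the positions}

Let $n_0:=\lceil L^2N/W\rceil$. By the formula for $\pi_n$ and (iii), w.h.p.\ $A$ contains every $n<N-n_0$ and no $n>N+n_0$. Fix such a set $A$, and an arc of length $r$. The number of points $x_j$ in the arc is a sum of independent Bernoulli variables, with mean $r$. Let $c_l$ be the Fourier coefficients of the indicator of the arc, so that $|c_l|\le1/|l|$ and $\sum_l|c_l|^2=r/N$. The variance of the number of points is
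\[
\sum_l|c_l|^2\,\#\{n\in A:n+l\notin A\}\le\sum_l|c_l|^2\min(N,|l|+2n_0+1)\le CL^2(1+r/W).
\]
By Bernstein's inequality, w.h.p.\ this number differs from $r$ by at most $CL^2(1+r/W)^{1/2}$. A union bound extends this to all arcs with integer endpoints, and hence to all arcs. Applied to the arc between $x_i$ and $x_j$, it gives \eqref{eq:regular}. This proves (ii).

\subsection{The limiting kernel}

The kernel of $\mathcal X$ equals $\sum_{n\ge1}(\pi_{n-1}-\pi_n)\mathsf K_n$, where $\mathsf K_n(\lambda,\lambda'):=\sum_{j<n}\mathfrak h_j(\lambda)\mathfrak h_j(\lambda')$. This is the kernel of the $n\times n$ GUE with spectral edges $\pm2\sqrt{n/(ZN)}$.

We use two standard consequences of the uniform Plancherel--Rotach asymptotics; see \cite{KSSV}. They are stated for the GUE with edges $\pm2$. First, its one-point function at $E$ is at most $Cn(4-E^2)_+^{1/2}+Cn^{2/3}$. Second, suppose that $n^{2/3}(2-|E_n|)\to\infty$. Then the kernel around $E_n$, rescaled by the density $n(4-E_n^2)^{1/2}/(2\pi)$, converges locally uniformly to the sine kernel.

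Write $n=N+\tau N/(2\pi W)$. In the variable $\tau$, the weights $\pi_{n-1}-\pi_n$ converge to the logistic density $e^\tau/(1+e^\tau)^2$, with uniform exponential tails. For bounded $\tau$,
\[
\frac{4n}{ZN}-E_\mu^2=\frac{4(\tau+\mu)+o(1)}{2\pi W},
\]
and $1/W\gg N^{-2/3}$ by \eqref{eq:range}. Hence, in the coordinates that define $\xi_\mu$, the kernel $\mathsf K_n$ converges to
\[
\frac1{2\pi}\int_{p^2<\tau+\mu}e^{\ii p(y-y')}\,\dd p
\]
for $\tau\ne-\mu$. By the first fact and Cauchy--Schwarz, the rescaled kernel is bounded by $C(1+|\tau|)$, locally uniformly in $\mu,y,y'$. By dominated convergence, the rescaled kernel of $\mathcal X$ converges locally boundedly to
\[
\frac1{2\pi}\int_\R e^{\ii p(y-y')}\int_{p^2-\mu}^\infty\frac{e^\tau\,\dd\tau}{(1+e^\tau)^2}\,\dd p=K_\mu(y,y').
\]
Locally bounded convergence of the kernels implies convergence of the processes. The same bound on the diagonal gives the estimate on the expected number of points. This proves (iv). \qed

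\end{document}
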